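# Ramsey classes with closures and forbidden monomorphisms

Claude

*Autonomous unpublished manuscript*

## (A girth Ramsey theorem for finite structures)

**Abstract.** Hubička and Nešetřil proved that a hereditary, locally finite subclass of a Ramsey class is Ramsey if it has strong amalgamation. We show that local finiteness need only be verified for structures whose small parts have *injective* completions. The reason is a girth Ramsey theorem for arbitrary finite structures with relations and functions: a Ramsey witness can be chosen so that each of its small parts lies in a tree-like amalgamation of parts of the target. This extends the theorem of Reiher and Rödl from edges of linear hypergraphs to arbitrary substructures. As applications, ordered graphs of girth at least $g$ with their closure form a Ramsey class, and every $\omega$-categorical Cherlin–Shelah–Shi class has a precompact Ramsey lift.

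## 1 Introduction

Since the 1970s, structural Ramsey theory has sought Ramsey witnesses that obey the same local restrictions as their targets. For finite structures $\mathbf A,\mathbf B,\mathbf C$, write $\mathbf C\to(\mathbf B)^{\mathbf A}_r$ if every $r$-colouring of the copies of $\mathbf A$ in $\mathbf C$ is constant on the copies inside some copy of $\mathbf B$. A class is *Ramsey* if it contains such a $\mathbf C$ for any two of its members $\mathbf A,\mathbf B$ and any $r$.

### Which local restrictions can be kept?

Two general answers are known.

The first is due to Hubička and Nešetřil [8, Theorems 2.11 and 2.18]. It applies to arbitrary structures, but it controls small parts of the witness only up to homomorphism. In its later formulation as a sparsening theorem ([6, Theorem 6.8], see also [7]), each small substructure has a homomorphism-embedding to a tree amalgamation of copies of $\mathbf B$. This cannot exclude a 4-cycle, which folds onto an edge. Accordingly, the Ramsey problem for graphs of girth at least five is left open in [8, Example 2.7], and the problem for large girth is listed in the survey [7, Section 8.1.2].

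The second is the girth Ramsey theorem of Reiher and Rödl [13], which continues the work of Nešetřil and Rödl [10]. Here small parts of the witness *embed* into forests of copies of the target. However, the target must be a linear hypergraph and only edges are coloured. The recent canonical theorem in [2] also concerns edge colourings.

This paper combines the generality of the first answer with the injectivity of the second (Theorem 2.4). The result is a Ramsey criterion with a weaker hypothesis than that of [8] (Theorem 2.2). Section 3 applies it to large girth and to forbidden monomorphisms.

The proof does not use [13]. It rests on two published results: the finite complexes without short holes of Januszkiewicz and Świątkowski [9], and the hypergraph container theorem [3, 14].

### 1.1 Preliminaries

We follow the terminology of [8]. A language $L$ may contain relation symbols and symbols for partial functions. Substructures are closed under the functions. Classes are closed under isomorphism.

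A structure is a *free amalgamation* of two substructures if it is their union, and every tuple of a relation and every tuple in the domain of a function lies in one of the two. It is *irreducible* if it is not a free amalgamation of two proper substructures. An irreducible substructure of a free amalgamation lies in one of the two sides.

A *homomorphism-embedding* is a homomorphism that is an embedding on every irreducible substructure. Let $\mathcal K$ be a class of irreducible structures and $\mathbf C'\in\mathcal K$.

- $\mathbf C'$ is a *$\mathcal K$-completion* of $\mathbf C$ if there is a homomorphism-embedding $\mathbf C\to\mathbf C'$.
- The completion is *strong* if this map can be chosen injective.
- $\mathbf C'$ is a *$\mathcal K$-completion with respect to copies of $\mathbf B$* if some map $C\to C'$ is an embedding on every copy of $\mathbf B$.

A structure is *ordered* if the relation $\le$ is a linear order of its vertices. Ordered structures are irreducible. Our examples use the following base class.

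**Theorem 1.1** ([8, Theorem 2.19]). *For every language containing $\le$, the class of all finite ordered structures is Ramsey.*

## 2 Construction of Ramsey classes

### 2.1 Statement of the results

**Definition 2.1.** Let $\mathcal R$ be a class of finite irreducible structures. A subclass $\mathcal K$ is *weakly locally finite* in $\mathcal R$ if for all $\mathbf B\in\mathcal K$ and $\mathbf C_0\in\mathcal R$ there is an $n$ with the following property. A finite structure $\mathbf C$ has a $\mathcal K$-completion with respect to copies of $\mathbf B$ whenever

1. there is a homomorphism-embedding $\mathbf C\to\mathbf C_0$,
2. all irreducible substructures of $\mathbf C$ belong to $\mathcal K$, and
3. every substructure of $\mathbf C$ generated by at most $n$ vertices has a **strong** $\mathcal K$-completion.

In the definition of local finiteness [8, Definition 2.8], condition 3 only provides completions that may identify vertices. Here more is known about $\mathbf C$, so every locally finite subclass is weakly locally finite.

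**Theorem 2.2.** *Let $\mathcal R$ be a Ramsey class of finite irreducible $L$-structures. Every hereditary, weakly locally finite subclass of $\mathcal R$ with the strong amalgamation property is Ramsey.*

This follows from a description of Ramsey witnesses that mentions no class.

**Definition 2.3.** A structure is a *tree with pieces* $\mathbf T_1,\dots,\mathbf T_q$ if it is obtained from $\mathbf T_1$ by freely amalgamating $\mathbf T_2,\dots,\mathbf T_q$ in turn, each over a substructure of a single earlier piece. These substructures are the *bases* of the tree.

**Theorem 2.4** (Girth Ramsey theorem for structures). *Let $\mathbf A,\mathbf B,\mathbf C_0$ be finite $L$-structures with $\mathbf C_0\to(\mathbf B)^{\mathbf A}_r$, and let $n\ge1$. There is a finite $L$-structure $\mathbf C$ such that:*

1. *$\mathbf C\to(\mathbf B)^{\mathbf A}_r$;*
2. *there is a homomorphism-embedding $\pi\colon\mathbf C\to\mathbf C_0$;*
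3. *every irreducible substructure of $\mathbf C$ lies in a copy of $\mathbf B$;*
4. *any $n$ vertices of $\mathbf C$ lie in a substructure that is a tree whose pieces lie in copies of $\mathbf B$ and whose bases embed into $\mathbf A$.*

*Remark.* Theorem 2.18 of [8] is phrased with closure descriptions, which encode partial functions by relations. We use the functions directly, and Definition 2.1 keeps the weak form of completion used in that theorem. If a base class supplies a witness that is not closed for a given description, [8, Lemma 2.28] replaces it by a closed one, to which Theorem 2.4 applies.

### 2.2 Proof structure

Most of the work concerns colourings of cliques in partite graphs without short induced cycles. Section 2.3 glues copies of a graph along the pattern of a complex from [9]. Section 2.4 finds a sparse Ramsey set in this complex. Section 2.5 uses that set to prove a partite lemma, and Section 2.6 gives one step of a partite construction. In Section 2.7 we encode structures by such graphs, representing vertices by cliques.

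Several ideas have earlier sources. The gluing is modelled on the development of a complex of groups and on Otto's acyclic covers [12]. Making a colour independent of one vertex at a time goes back to Erdős and Rado. Colouring a vertex by the pattern on its star is used in [10, 13]. Lemma 2.9 is a transference argument of the kind introduced in [5, 15]. The induction over pictures is the partite construction of Nešetřil and Rödl [11].

### 2.3 Graphs without short holes

In Sections 2.3–2.6 all graphs are finite and an integer $\ell\ge4$ is fixed.

A graph is *$I$-partite* if each vertex has a *type* in $I$ and adjacent vertices have different types. A *$J$-clique* is a clique whose set of types is exactly $J$. The empty set counts as a clique. Copies of partite graphs are induced and preserve types.

A *hole* is an induced cycle of length at least four. A graph is *$\ell$-chordal* if it has no hole of length at most $\ell$. A graph with no holes has a *clique tree*: a tree on its maximal cliques in which those containing any given vertex form a subtree.

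A vertex set $S$ is *convex* if it contains every induced path of length at most $\ell-2$ whose ends are in $S$. Equivalently, there is no *detour*: an induced path of length between $2$ and $\ell-2$ that meets $S$ exactly in its ends.

Cliques are convex. Convexity is preserved by intersections and by restriction to induced subgraphs. A convex subset of a convex induced subgraph is convex. We write $N(u)$ and $N[u]$ for open and closed neighbourhoods.

**Observation 2.5.**

(a) *In an $\ell$-chordal graph every set $N[u]$ is convex.*

(b) *A free amalgamation of $\ell$-chordal graphs $G_1,G_2$ over a set that is convex in $G_1$ is $\ell$-chordal.*

*Proof.* (a) A detour together with $u$ is a hole of length at most $\ell$.

(b) A hole of length at most $\ell$ must meet both $G_1\setminus G_2$ and $G_2\setminus G_1$. A maximal arc of it in $G_1\setminus G_2$, together with its two neighbours on the hole, is a detour in $G_1$. ∎

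In an $X$-partite graph we call the $X$-cliques *chambers*, and write $\gamma(x)$ for the vertex of type $x$ in a chamber $\gamma$. The *$x$-panel* of $\gamma$ is the set of chambers that agree with $\gamma$ in all types other than $x$.

**Theorem 2.6** (Januszkiewicz and Świątkowski [9, Proposition 19.1]). *For every finite $X\neq\emptyset$, $m\ge2$ and $N\ge5$ there is a finite non-empty $X$-partite $N$-chordal graph in which every clique lies in a chamber and every panel has exactly $m$ elements.*

In the language of [9], take an $(N+1)$-systolic simplex of finite groups of dimension $|X|$, with the trivial group on the simplex and $\mathbb Z_m$ on each face of codimension one. The graph is the 1-skeleton of a vertex link in its development. Another construction is given in [1, Section 3].

We call such a graph with $N=(\ell+1)|X|$ an *$(X,m)$-frame*.

Let $Z$ be an $(X,m)$-frame, let $G$ be a graph, and let $(S_x)_{x\in X}$ be subsets of $V(G)$. For $w\in V(G)$ and a chamber $\gamma$ put
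$$[w,\gamma]=\bigl(w,\{\gamma(x):w\notin S_x\}\bigr).$$
The graph $G\otimes Z$ has these pairs as vertices. Its edges are the pairs $[w,\gamma][w',\gamma]$ with $ww'\in E(G)$. Types, if present, are inherited from $G$.

For $S\subseteq V(G)$ write $[S,\gamma]=\{[w,\gamma]:w\in S\}$. The *bag* $[V(G),\gamma]$ induces a copy of $G$. A vertex $(w,f)$ lies in the bag of $\gamma$ exactly when $f\subseteq\gamma$. Moreover,
$$[w,\gamma]=[w,\delta]\iff w\in S_x\text{ for every $x$ with }\gamma(x)\ne\delta(x).\tag{1}$$

**Lemma 2.7.**

(a) *Let $M$ be a non-empty connected set of at most $\ell$ vertices of $G\otimes Z$, disjoint from the bag of $\gamma$. There is $x\in X$ such that $\delta(x)\neq\gamma(x)$ for every chamber $\delta$ whose bag meets $M$. Every vertex of the bag of $\gamma$ with a neighbour in $M$ then lies in $[S_x,\gamma]$.*

(b) *Let $E$ be an induced subgraph of $G\otimes Z$, and let $E_\gamma$ be its intersection with the bag of $\gamma$. Suppose that each $E_\gamma$ is $\ell$-chordal and each $[S_x,\gamma]\cap E$ is convex in $E_\gamma$. Then $E$ is $\ell$-chordal.*

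*Proof.* Consider at most $\ell+1$ chambers, with union $W$. The graph $Z[W]$ has no holes, so it has a clique tree $T$. Extend the maximal clique at each node $t$ to a chamber $\gamma_t$. By maximality, $\gamma_t\cap W$ is that clique. Hence the $\gamma_t$ are distinct and include the given chambers. For every clique $f\subseteq W$, the nodes with $f\subseteq\gamma_t$ form a non-empty subtree.

(a) Apply this to $\gamma$ and to at most $\ell$ chambers whose bags cover the vertices and edges of a spanning tree of $M$. Let $\gamma=\gamma_{t_0}$.

For each vertex of $M$, the nodes whose bags contain it form a subtree avoiding $t_0$. The subtrees of vertices adjacent in the spanning tree meet. So all these subtrees lie in one component $T'$ of $T-t_0$.

Let $t_1\in T'$ be the neighbour of $t_0$, and choose $x$ with $\gamma_{t_1}(x)\ne\gamma(x)$. Then no $\gamma_t$ with $t\in T'$ contains $\gamma(x)$.

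Suppose that the bag of $\delta$ contains $(w,f)\in M$ and that $\delta(x)=\gamma(x)$. Then $f\cup\{\gamma(x)\}$ is a clique in $W$, so it lies in some $\gamma_t$. Since $f\subseteq\gamma_t$, we have $t\in T'$, a contradiction.

The last assertion follows from (1), because every edge lies in a bag.

(b) Let $U$ be a hole of length at most $\ell$ in $E$. Apply the construction to at most $\ell$ chambers whose bags cover its edges. The sets $U_t=U\cap E_{\gamma_t}$ form a tree decomposition of $U$, and each induces an $\ell$-chordal graph.

For adjacent nodes $t,t'$, equation (1) shows that $U_t\cap U_{t'}$ is the intersection of $U_t$ with some of the sets $[S_x,\gamma_t]$. It is therefore convex in $U_t$. Adding the nodes of $T$ one leaf at a time, Observation 2.5(b) shows that $U$ is $\ell$-chordal, which is absurd. ∎

### 2.4 Monochromatic corners

A *corner* with *centre* $\gamma$ is a family of chambers $(h_x)_{x\in X}$ such that $h_x$ differs from $\gamma$ exactly in type $x$. The centre is not a member of the corner.

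We use the following case of the container theorem. Edges are counted with multiplicity, and $\Delta_j$ is the largest number of edges containing a given set of $j$ vertices.

**Theorem 2.8** (Balogh, Morris and Samotij [3, Theorem 2.2]). *For all $s\in\mathbb N$ and $c,\varepsilon>0$ there is $\Lambda>0$ such that the following holds. Let $\mathcal G$ be an $s$-uniform hypergraph with $v$ vertices, let $\alpha\ge\varepsilon$, and let $\tau\in(0,1)$. Suppose that every set of at least $\alpha v$ vertices spans at least $\varepsilon e(\mathcal G)$ edges, and that*
$$\Delta_j\le c\,\tau^{j-1}e(\mathcal G)/v\qquad(1\le j\le s).$$
*Then there are a family $\mathcal S$ of vertex sets of size at most $\Lambda\tau v$ and sets $f(S)$, $S\in\mathcal S$, of size less than $\alpha v$, such that every independent set $U$ satisfies $S\subseteq U\subseteq S\cup f(S)$ for some $S\in\mathcal S$.*

**Lemma 2.9.** *Let $|X|=s\ge2$ and $r\ge1$. If $m$ is large enough, every $(X,m)$-frame has a set $H$ of chambers such that each panel contains at most one member of $H$, and every $r$-colouring of $H$ has a monochromatic corner.*

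*Proof.* Let $\mathcal G$ have the $v$ chambers as vertices and one edge for each corner. Put $d=m-1$. Then $e(\mathcal G)=vd^s$ and $v\ge m^2$. All asymptotics below are for $m\to\infty$.

*Degrees.* We have $\Delta_1\le sd^s$. Two members of a corner, with their indices, determine its centre. Hence $\Delta_j\le s^jd^{s-j}$ for $j\ge2$. Since $s(j-1)/(s-1)\le j$ for $j\le s$, the degree conditions of Theorem 2.8 hold with
$$c=s^s,\qquad \tau=d^{-s/(s-1)}.$$

*Dense sets.* Put $\alpha=1/(50r)$, and let $U$ be a set of at least $\alpha v$ chambers. Call a panel *light* if it has fewer than $\alpha m/(2s)$ members in $U$. There are $sv/m$ panels, so at most $\alpha v/2$ members of $U$ lie in a light panel.

For $m\ge4s/\alpha$, every other member of $U$ is the centre of at least $(\alpha m/(4s))^s$ corners inside $U$. Thus Theorem 2.8 applies with $\varepsilon=(\alpha/2)(\alpha/(4s))^s$, which does not depend on $m$.

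*Random choice.* Put $p=m^{-1-1/s}$ and $\mu=pv$. Then
$$\tau/p\to0,\qquad pm\to0,\qquad\mu\to\infty.$$
Let $R$ contain each chamber independently with probability $p$, and put $t=\mu/(8r)$. For $S\in\mathcal S$, the probability that $S\subseteq R$ and $|R\cap(f(S)\setminus S)|\ge t$ is at most
$$p^{|S|}(\mathrm e\alpha\mu/t)^t\le p^{|S|}2^{-t}.$$
Also,
$$\sum_{S\in\mathcal S}p^{|S|}\le\sum_{j\le\Lambda\tau v}\frac{\mu^j}{j!}\le\Bigl(\frac{\mathrm e\mu}{\Lambda\tau v}\Bigr)^{\Lambda\tau v}=\mathrm e^{o(\mu)}.$$
So, with probability tending to one, every corner-free subset of $R$ has at most $\Lambda\tau v+t\le\mu/(4r)$ elements.

With probability tending to one we also have $|R|\ge3\mu/4$. The expected number of members of $R$ sharing a panel with another member is at most $\mu smp=o(\mu)$. Hence we can choose $R$ as above so that deleting all such members leaves a set $H$ with $|H|\ge\mu/2$.

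Every $r$-colouring of $H$ has a class of size at least $\mu/(2r)$, and this class contains a corner. ∎

### 2.5 Partite lemma

The next lemma is the central step. It makes the colour of a clique independent of its vertex of one given type.

**Lemma 2.10.** *Let $G$ be an $I$-partite $\ell$-chordal graph, let $X$ be the set of its vertices of a given type, and let $r\ge1$. There is an $I$-partite $\ell$-chordal graph $D$ with the following property. For every $r$-colouring $\chi$ of the cliques of $D$, there is an embedding $\varphi\colon G\to D$ with convex image such that*
$$\chi(\varphi(K\cup\{x\}))=\chi(\varphi(K\cup\{x'\}))$$
*whenever $x,x'\in X$ and $K\subseteq N(x)\cap N(x')$ is a clique.*

*Proof.* We may assume $|X|\ge2$. Put $Y=V(G)\setminus X$. Take an $(X,m)$-frame $Z$ and a set $H$ given by Lemma 2.9 for $r^{2^{|Y|}}$ colours.

We use two products.

- Form $G\otimes Z$ with $S_x=N_G[x]$. It is $\ell$-chordal by Observation 2.5(a) and Lemma 2.7(b).
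- Let $\widehat G$ be $G[Y]$ with a new vertex $*$, of the given type, joined to all of $Y$. Form $\widehat G\otimes Z$ with $S_x=N_G(x)$.

The vertices $[y,\gamma]$ with $y\in Y$, and the edges between them, are the same in both products.

Write $h^*=[*,h]$ and call it an *apex*. Let $D$ be the subgraph of $\widehat G\otimes Z$ induced by all the vertices $[y,\gamma]$, $y\in Y$, and the apexes $h^*$ with $h\in H$. Note that $N_D(h^*)=[Y,h]$.

*The graph $D$ is $\ell$-chordal.* Suppose that $U$ is a hole of length at most $\ell$ in $D$. Let $h^*$ be an apex on $U$, with neighbours $a,b$ on $U$. The set $U\setminus\{h^*,a,b\}$ is non-empty, connected and disjoint from the bag of $h$. By Lemma 2.7(a), there is $x$ with $a,b\in[N_G(x),h]$.

In $G\otimes Z$, the neighbourhood of the vertex $[x,h]$ is $[N_G(x),h]\subseteq[Y,h]$. Therefore replacing $h^*$ by $[x,h]$ preserves its adjacencies on $U$.

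Make this replacement for every apex of $U$. The new vertices are pairwise non-adjacent. They are distinct, because $[x,h]=[x,h']$ would put $h$ and $h'$ in one panel. We obtain a hole of the same length in $G\otimes Z$, a contradiction.

*Corners give convex copies.* Let $(h_x)_{x\in X}$ be a corner in $H$ with centre $\gamma$. Then $\gamma\notin H$. Define
$$\varphi(y)=[y,\gamma]\quad(y\in Y),\qquad\varphi(x)=h_x^*\quad(x\in X).$$
By (1), $[y,\gamma]=[y,h_x]$ holds exactly when $y\in N_G(x)$. Hence $\varphi$ is an embedding.

Suppose that $P$ is a detour for $\varphi(G)$. Apply Lemma 2.7(a) to $\gamma$ and the connected set $V(P)\setminus[Y,\gamma]$, obtaining $x\in X$.

An end of $P$ in $[Y,\gamma]$ lies in $[N_G(x),\gamma]$. An end of the form $h_{x'}^*$ satisfies $h_{x'}(x)\ne\gamma(x)$, so $x'=x$. Thus both ends lie in $\varphi(N_G[x])$. Being non-adjacent, they both lie in
$$\varphi(N_G(x))=[N_G(x),h_x].$$

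In particular, both ends are neighbours of $h_x^*$, and $h_x^*$ is not on $P$. Observation 2.5(a) in $D$ gives $P\subseteq[Y,h_x]$. So $P$ corresponds to an induced path in $G[Y]$ with ends in $N_G(x)$. Observation 2.5(a) in $G$ now gives $P\subseteq[N_G(x),h_x]\subseteq\varphi(G)$, a contradiction.

*The colouring.* Given $\chi$, colour each $h\in H$ by the function
$$K\longmapsto\chi([K,h]\cup\{h^*\})$$
on the cliques of $G[Y]$. Take a monochromatic corner and its embedding $\varphi$. For a clique $K\subseteq N_G(x)$ we have $\varphi(K\cup\{x\})=[K,h_x]\cup\{h_x^*\}$. The colour of this clique does not depend on $x$. ∎

**Lemma 2.11** (Partite lemma). *Let $G$ be an $I$-partite $\ell$-chordal graph, $J\subseteq I$ and $r\ge1$. There is an $I$-partite $\ell$-chordal graph $D$ such that every $r$-colouring of its $J$-cliques is constant on the $J$-cliques of some convex copy of $G$.*

*Proof.* We use induction on $|J|$. For $J=\emptyset$ take $D=G$. Otherwise choose $i\in J$, and let $G'$ satisfy the lemma for $G$ and $J\setminus\{i\}$. Obtain $D$ by applying Lemma 2.10 to $G'$ and the type $i$.

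For any colouring there is a convex copy of $G'$ in which the colour of a $J$-clique is determined by its $(J\setminus\{i\})$-subclique. This defines a colouring of the $(J\setminus\{i\})$-cliques of $G'$, where those in no $J$-clique are coloured arbitrarily. The choice of $G'$ gives the required copy of $G$. ∎

### 2.6 Partite construction

We must also control the cliques involving types outside $J$. For this we choose copies at random, one in each bag.

**Lemma 2.12.** *Let $\Pi$ be an $I$-partite $\ell$-chordal graph, $J\subseteq I$ and $r\ge1$. There is an $I$-partite $\ell$-chordal graph $\Pi'$ with a family of copies of $\Pi$, called standard, such that:*

(i) *every $r$-colouring of the $J$-cliques of $\Pi'$ is constant on the $J$-cliques of some standard copy;*

(ii) *every vertex whose type is outside $J$ lies in a standard copy together with all its neighbours.*

*Proof.* If $\Pi$ has at most one $J$-clique, take $\Pi'=\Pi$. Otherwise, let $P$ be the subgraph of $\Pi$ induced by the types in $J$. Lemma 2.11, applied to the $J$-partite graph $P$, gives a $J$-partite graph $D$. Let $\mathcal C$ be the set of embeddings $P\to D$ with convex image.

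Form $D^+$ by freely attaching to $D$, for every $c\in\mathcal C$, a copy $\Pi^c$ of $\Pi$ along $c(P)$. Each subgraph $D\cup\Pi^c$ is $\ell$-chordal by Observation 2.5(b).

Let $X$ be the set of $J$-cliques of $D$, and put $S_x=x$ for $x\in X$. Take an $(X,m)$-frame $Z$ with $m>|X||\mathcal C|\ln r$, and let $v$ be its number of chambers. For every chamber $\gamma$ choose $c_\gamma\in\mathcal C$ uniformly and independently.

Let $\Pi'$ be the subgraph of $D^+\otimes Z$ induced by the union of the sets $[D\cup\Pi^{c_\gamma},\gamma]$. Its standard copies are the graphs $[\Pi^{c_\gamma},\gamma]$.

A vertex of $D^+\setminus D$ belongs to no $S_x$, so each of its copies lies in just one bag. This proves (ii). It also shows that $\Pi'$ meets the bag of $\gamma$ exactly in $[D\cup\Pi^{c_\gamma},\gamma]$. Since the sets $S_x$ are cliques, Lemma 2.7(b) shows that $\Pi'$ is $\ell$-chordal.

Every $J$-clique of a standard copy has the form $[x,\gamma]$ with $x\in X$. By (1), this clique depends only on $x$ and the $x$-panel of $\gamma$. So there are at most $|X|v/m$ such cliques, and they do not depend on the random choices.

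Fix a colouring of them. For each $\gamma$, at least one $c\in\mathcal C$ would make the standard copy at $\gamma$ monochromatic. The probability that no standard copy is monochromatic is therefore at most $\mathrm e^{-v/|\mathcal C|}$. Since
$$r^{|X|v/m}\,\mathrm e^{-v/|\mathcal C|}<1,$$
some choice of the $c_\gamma$ satisfies (i) for all colourings. ∎

### 2.7 Proofs of Theorems 2.4 and 2.2

*Proof of Theorem 2.4.* If $\mathbf B$ contains no copy of $\mathbf A$, take $\mathbf C=\mathbf B$.

Otherwise, let $\mathcal B$ be the family of vertex sets of copies of $\mathbf B$ in $\mathbf C_0$. Let $\mathcal A=\{A_1,\dots,A_b\}$ be the family of vertex sets of those copies of $\mathbf A$ that lie in a member of $\mathcal B$.

Our set of types is $I=\mathcal A\cup\mathcal B$. For $U\subseteq C_0$ put
$$J(U)=\{Q\in I:U\not\subseteq Q\},$$
and write $J(v)$ for $J(\{v\})$. Note that $U\subseteq U'$ implies $J(U)\subseteq J(U')$. Set $\ell=\max\{4,n|I|\}$.

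**The pictures.** Let $\Pi_0$ be the disjoint union of cliques $K_Q$, $Q\in\mathcal B$, where $K_Q$ is a $J(Q)$-clique. For $j=1,\dots,b$, obtain $\Pi_j$ from $\Pi_{j-1}$ by Lemma 2.12 with $J=J(A_j)$.

Call a clique *small* if its set of types is contained in some $J(A_j)$. Each picture is $\ell$-chordal and has the following property:

> $(\ast)$ Every clique that is not small forms, together with all its common neighbours, a $J(Q)$-clique for some $Q\in\mathcal B$.

This is clear for $\Pi_0$. A clique of $\Pi_j$ that is not small has a vertex of type outside $J(A_j)$. By Lemma 2.12(ii), the clique and its common neighbours lie in a standard copy of $\Pi_{j-1}$. So $(\ast)$ follows by induction.

Finally, extend each small maximal clique of $\Pi_b$ to a $J(Q)$-clique for some $Q\in\mathcal B$, using new vertices with no further neighbours. This is possible because every $A_j$ lies in a member of $\mathcal B$. Call the resulting graph $\Pi$. It is $\ell$-chordal by Observation 2.5(b), and it still satisfies $(\ast)$. Every clique of $\Pi$ lies in a $J(Q)$-clique with $Q\in\mathcal B$.

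**The structure.** The vertices of $\mathbf C$ are the pairs $(v,f)$, where $v\in C_0$ and $f$ is a $J(v)$-clique of $\Pi$. Put $\pi(v,f)=v$. For $U\subseteq V(\Pi)$ let
$$\rho(U)=\{(v,f)\in C:f\subseteq U\}.$$
Clearly $\rho(U)\cap\rho(U')=\rho(U\cap U')$.

Let $K$ be a clique. It contains a $J(v)$-clique exactly when $v$ belongs to every $Q\in I$ that is not a type of $K$. That $J(v)$-clique is then unique. Hence $\pi$ maps $\rho(K)$ bijectively onto
$$\overline K=\bigcap\{Q\in I:\ K\text{ has no vertex of type }Q\}.\tag{2}$$
This is an intersection of a non-empty family of substructures of $\mathbf C_0$, so it is a substructure. If $K$ is a $J(Q)$-clique with $Q\in I$, then $\overline K=Q$. If $K$ is small, then $\overline K$ lies in some $A_j$.

Give each $\rho(K)$ the structure of $\overline K$, pulled back by $\pi$. These structures agree on overlaps, because $\rho(K)\cap\rho(K')=\rho(K\cap K')$ is a substructure of both. Let $\mathbf C$ be their union.

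Then $\pi$ is a homomorphism and an embedding on each $\rho(K)$. Each $\rho(K)$ lies in a copy of $\mathbf B$.

Consider a tuple of a relation, or a tuple in the domain of a function, that lies in $\rho(U)$. It lies in some $\rho(K)$, and hence in the substructure $\rho(K\cap U)$. It follows that $\rho(U)$ is a substructure, and that:

> $(\dagger)$ If every clique inside $U\cup U'$ lies in $U$ or in $U'$, then $\rho(U\cup U')$ is the free amalgamation of $\rho(U)$ and $\rho(U')$ over $\rho(U\cap U')$.

**Properties 2 and 3.** Let $\mathbf E$ be an irreducible substructure of $\mathbf C$, and let $U$ be the union of the cliques $f$ with $(v,f)\in E$.

Suppose that $u,u'\in U$ are distinct and non-adjacent. By $(\dagger)$, $\mathbf C$ is the free amalgamation of $\rho(V(\Pi)\setminus\{u\})$ and $\rho(V(\Pi)\setminus\{u'\})$. But $\mathbf E$ lies in neither side, a contradiction.

So $U$ is a clique and $E\subseteq\rho(U)$. Both properties follow.

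**Property 4.** Given at most $n$ vertices $(v,f)$, let $U$ be the union of their cliques $f$. They all lie in $\rho(U)$. Since $|U|\le\ell$, the graph $\Pi[U]$ has no holes.

Using a clique tree, enumerate its maximal cliques as $K_1,\dots,K_q$ so that each $K_j$ with $j>1$ is adjacent in the tree to an earlier $K_i$. Then
$$K_j\cap(K_1\cup\dots\cup K_{j-1})=K_i\cap K_j,$$
and every clique inside $K_1\cup\dots\cup K_j$ lies in one of $K_1,\dots,K_j$. By $(\dagger)$, $\rho(U)$ is a tree with pieces $\rho(K_j)$ and bases $\rho(K_i\cap K_j)$.

Since $K_i\cup K_j$ is not a clique, $(\ast)$ shows that $K_i\cap K_j$ is small. By (2), the corresponding base embeds into $\mathbf A$.

**Property 1.** Colour the copies of $\mathbf A$ in $\mathbf C$. If $K$ is a $J(A_j)$-clique, then $\rho(K)$ is a copy of $\mathbf A$; give $K$ its colour.

Apply Lemma 2.12(i) for $j=b,\dots,1$. We find a copy of $\Pi_0$ in which, for each $j$, all $J(A_j)$-cliques have one colour. Give this colour to $A_j$, and colour the other copies of $\mathbf A$ in $\mathbf C_0$ arbitrarily.

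Some $Q\in\mathcal B$ is monochromatic. In our copy of $\Pi_0$, the clique $K_Q$ gives a copy $\rho(K_Q)$ of $\mathbf B$. The copies of $\mathbf A$ inside it are the structures $\rho(K)$, where $K$ is the $J(A_j)$-subclique of $K_Q$ for some $A_j\subseteq Q$. They all have the same colour. ∎

**Lemma 2.13.** *Let $\mathcal K$ be a hereditary class of finite irreducible structures with strong amalgamation. Every substructure of a tree with pieces in $\mathcal K$ has a strong $\mathcal K$-completion.*

*Proof.* Strong completions restrict to substructures, so it suffices to treat the whole tree. We use induction on the number of pieces.

Take a strong completion of the tree without its last piece. The last base is irreducible, so it is embedded in this completion. Strongly amalgamate the completion and the last piece over that base.

This gives an injective homomorphism from the tree to a member of $\mathcal K$. It is a homomorphism-embedding, because each irreducible substructure lies on one side of the last free amalgamation. ∎

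*Proof of Theorem 2.2.* Let $\mathcal K$ be the subclass, and let $\mathbf A,\mathbf B\in\mathcal K$ and $r\ge1$. Choose $\mathbf C_0\in\mathcal R$ with $\mathbf C_0\to(\mathbf B)^{\mathbf A}_r$. Take $n$ from Definition 2.1 and $\mathbf C$ from Theorem 2.4.

By heredity and Lemma 2.13, $\mathbf C$ satisfies the three conditions of Definition 2.1. So there are $\mathbf C'\in\mathcal K$ and a map $C\to C'$ that embeds every copy of $\mathbf B$.

A colouring of the copies of $\mathbf A$ in $\mathbf C'$ pulls back to those copies in $\mathbf C$ that lie in a copy of $\mathbf B$. The image of a monochromatic copy of $\mathbf B$ is monochromatic. Hence $\mathbf C'\to(\mathbf B)^{\mathbf A}_r$. ∎

## 3 Examples of Ramsey classes

### 3.1 Graphs of large girth

Fix $g\ge3$. Call a path *short* if its length is less than $g/2$. In a graph of girth at least $g$, a short path is the unique shortest path between its ends.

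If $u,v$ are the ends of a short path of length at least two, let $F(u,v)$ be the neighbour of $u$ on it. Let $\mathcal K_g$ be the class of finite ordered graphs of girth at least $g$, equipped with this partial function. Substructures correspond to vertex sets that contain every short path between their vertices. For $g=5$ this is the closure considered in [8, Example 2.7].

**Corollary 3.1.** *The class $\mathcal K_g$ is Ramsey for every $g$.*

*Proof.* The class is hereditary. To check strong amalgamation, freely amalgamate two underlying graphs over a common substructure. A path that leaves the base and returns to a different base vertex has length at least $g/2$. A cycle contained in neither side includes two edge-disjoint paths of this kind, so it has length at least $g$. For the same reason, each side contains all short paths between its vertices. Extending the two orders gives a strong amalgamation.

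We verify Definition 2.1 in the class of all ordered structures, with $n=g$. Let $\mathbf C$ satisfy its three conditions. The substructure generated by an edge is irreducible, so by condition 2 the edge relation of $\mathbf C$ is a graph. By condition 3, this graph has girth at least $g$.

Let $P$ be a short path whose ends $u,v$ lie in a copy $\widetilde{\mathbf B}$ of $\mathbf B$. Let $f$ be the injective map to a strong completion of the substructure generated by $P$. The substructure $\mathbf E$ generated by $u,v$ lies in $\widetilde{\mathbf B}$, so it is irreducible and $f$ embeds it. Thus $f(E)$ contains the short path $f(P)$. By injectivity, $P\subseteq E\subseteq\widetilde B$.

Order the graph of $\mathbf C$ according to its projection to $\mathbf C_0$, breaking ties arbitrarily. Define $F$ from its short paths. By the previous paragraph, the result is a $\mathcal K_g$-completion with respect to copies of $\mathbf B$. Now apply Theorems 1.1 and 2.2. ∎

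### 3.2 Hypergraphs

Let $\mathbf B$ be any ordered $k$-uniform hypergraph and let $\mathbf A$ be an edge. Theorems 1.1 and 2.4 give a Ramsey hypergraph in which any $n$ vertices lie in a tree of parts of $\mathbf B$, glued along sets of at most $k$ vertices. No linearity is assumed.

If $\mathbf B$ is linear, add functions sending two distinct vertices of an edge to each vertex of that edge. The bases are then empty, single vertices or edges. Extending the pieces freely to copies of $\mathbf B$ recovers [13, Theorem 1.6].

### 3.3 Cherlin–Shelah–Shi classes

Let $\mathcal M$ be a finite family of finite connected structures in a finite relational language. Let $\mathrm{Forb_m}(\mathcal M)$ be the class of finite or countable structures admitting no monomorphism from a member of $\mathcal M$.

In [8, Section 4.4.2], the following conclusion is obtained under an additional hypothesis. Each member of $\mathcal M$ is required either to have no homomorphism-embedding to the universal structure, or to be built from irreducible structures by free amalgamations over irreducible substructures. We need no such hypothesis.

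**Corollary 3.2.** *Suppose that $\mathrm{Forb_m}(\mathcal M)$ contains an existentially complete $\omega$-categorical universal structure $\mathbf U$. Then the class of finite algebraically closed substructures of $\mathbf U$ has a precompact Ramsey lift.*

*Proof.* Lift these substructures by

- relations naming the orbits of $\mathrm{Aut}(\mathbf U)$ on tuples,
- an arbitrary linear order, and
- functions listing the algebraic closure of each tuple in that order.

Call the resulting class $\mathcal K$. It is hereditary. By $\omega$-categoricity each structure has finitely many lifts, so the lift is precompact.

The theory of $\mathbf U$ is model complete [4], so every orbit is defined by an existential formula. Since $\mathrm{Forb_m}(\mathcal M)$ is closed under disjoint unions, every orbit of vertices is infinite, and the empty set is algebraically closed. Neumann's separation lemma gives strong amalgamation over algebraically closed sets. Hence $\mathcal K$ has strong amalgamation.

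Let $\mathbf A,\mathbf B\in\mathcal K$. Extend $\mathbf B$ to $\widehat{\mathbf B}\in\mathcal K$ containing witnesses for the existential formula that defines the orbit of an enumeration of $B$. Apply Theorems 1.1 and 2.4 to $\mathbf A$ and $\widehat{\mathbf B}$, with $n$ the largest size of a member of $\mathcal M$. This gives $\mathbf C$ and $\pi$.

By Lemma 2.13, any $n$ vertices of $\mathbf C$ map injectively and homomorphically into a member of $\mathcal K$. Thus the reduct of $\mathbf C$ to the original language lies in $\mathrm{Forb_m}(\mathcal M)$, and we may regard it as a substructure of $\mathbf U$.

Order $C$ according to $\pi$, breaking ties arbitrarily, and extend this order to the algebraic closure of $C$. This defines $\mathbf C'\in\mathcal K$.

In each copy of $\widehat{\mathbf B}$ in $\mathbf C$, the part corresponding to $\mathbf B$ has the correct orbit in $\mathbf U$, because the witnesses are present. It also has the correct order. So this part carries the same structure in $\mathbf C'$ as in $\mathbf C$.

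Given a colouring of the copies of $\mathbf A$ in $\mathbf C'$, transfer it to those copies in $\mathbf C$ that are also copies in $\mathbf C'$, and colour the others arbitrarily. A monochromatic copy of $\widehat{\mathbf B}$ in $\mathbf C$ then contains a monochromatic copy of $\mathbf B$ in $\mathbf C'$. ∎
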